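\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\fg}{\mathfrak g}\newcommand{\fb}{\mathfrak b}\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\fX}{\mathfrak X}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}\newcommand{\cR}{\mathcal R}
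\newcommand{\cH}{\mathcal H}\newcommand{\cE}{\mathcal E}\newcommand{\cC}{\mathcal C}
\newcommand{\bh}{\mathbf h}\newcommand{\ba}{\mathbf a}
\newcommand{\tM}{\widetilde M}\newcommand{\tP}{\widetilde P}
\newcommand{\Fil}{\mathrm{Fil}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\Drig}{D_{\mathrm{rig}}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\Frac}{Frac}

\title{Companion points with non-regular weights, without patching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine all companion points on the eigenvariety of a definite unitary group, and all companion constituents in its completed cohomology, attached to an absolutely irreducible generic crystalline Galois representation with arbitrary Hodge--Tate weights. Nothing is assumed about $p$, the tame level or the residual representation. This removes the Taylor--Wiles hypothesis from Wu's theorems in non-regular weights. We also treat generic de Rham points that are not crystalline, and generic points of regular integral weight that are not de Rham.
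\end{abstract}
\maketitle

\section{Introduction}

Several overconvergent eigenforms of finite slope can share one Galois representation. For instance, if the representation attached to an ordinary $p$-adic eigenform of weight one is unramified at $p$, each of its Frobenius eigenvalues should be the $U_p$-eigenvalue of an eigenform. Buzzard and Taylor \cite{BT} obtained these companion forms from a modularity lifting theorem, hence under hypotheses on the residual representation. For $\GL_n$, Breuil \cite{Bre} and Hansen \cite{Han} have conjectured a complete list of companion forms. We prove their conjecture for generic crystalline representations of any weight, with no residual hypothesis.

Let $F$ be an imaginary quadratic extension of a totally real field $F^+$ in which all places $v\mid p$ split. Let $G$ be a definite unitary group of rank $n\ge2$ over $F^+$ that splits over $F$, so that $G_p=G(F^+\otimes\Q_p)\simeq\prod_{v\mid p}\GL_n(F_v^+)$. For any tame level $U^p$ we have the space $\widehat S(U^p,L)$ of $p$-adic automorphic forms and the eigenvariety $Y(U^p)$. A point of $Y(U^p)$ is a pair $(\rho,\delta)$, where $\rho$ is an $n$-dimensional semisimple representation of $\mathrm{Gal}(\overline F/F)$ and $\delta$ is a character of the diagonal torus $T\subset G_p$. We write $\rho_v$ for the restriction of $\rho$ at a chosen place above $v$.

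Suppose that $\rho$ has integral Sen weights. Let $\Omega$ be the set of all $\bh=(h_{\tau,i})$ such that, for each embedding $\tau:F_v^+\to L$, the tuple $(h_{\tau,1},\dots,h_{\tau,n})$ is an ordering of the $\tau$-Sen weights. In the Bruhat order on $\Omega$, one lowers $\bh$ by exchanging two entries $h_{\tau,i}>h_{\tau,j}$ with $i<j$. A \emph{refinement} of $\rho$ is a family $\phi=(\phi_{v,i})$ of smooth characters such that each $\Drig(\rho_v)[1/t]$ has an increasing filtration with graded pieces $\cR(\phi_{v,1})[1/t],\dots,\cR(\phi_{v,n})[1/t]$.

We call $\rho$ \emph{multiplicity free} if $\phi_{v,i}\ne\phi_{v,j}$ for $i\neq j$. The filtrations are then determined by $\phi$, and they cut out triangulations of the $\Drig(\rho_v)$ whose weights form an element $\bh_\phi\in\Omega$. We call $\rho$ \emph{generic} if moreover no subquotient of any $\Drig(\rho_v)[1/t]$ is the direct sum of two rank one objects whose characters have ratio $|\cdot|_v$. For crystalline $\rho_v$ this is the usual condition $\varphi_{v,i}\varphi_{v,j}^{-1}\notin\{1,q_v\}$ on the Frobenius eigenvalues. Put
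\begin{gather*}
\lambda(\bh)=(h_{\tau,i}+i-1)_{\tau,i},\qquad \psi_\phi=(\phi_{v,i}|\cdot|_v^{n-i})_{v,i},\qquad \delta_{\phi,\bh}=z^{\lambda(\bh)}\psi_\phi,\\
W(\rho)=\{\delta_{\phi,\bh}\mid \phi\text{ a refinement of }\rho,\ \bh\ge\bh_\phi\}.
\end{gather*}
The conjecture says that $W(\rho)$ is the set of characters over $\rho$ on $Y(U^p)$. Starting from one point, one must (a) change the weight $\bh$ and (b) change the refinement $\phi$. The companion constituents are the Orlik--Strauch representations $C(\phi,\bh)=\cF_{\overline B}^{G_p}(\overline L(-\lambda(\bh)),\psi_\phi\delta_B^{-1})$.

\begin{theorem}[Theorem \ref{main} and Corollary \ref{socle}]\label{intro}
Let $(\rho,\delta)\in Y(U^p)$, where $\rho$ is absolutely irreducible, has integral Sen weights and is generic. Assume one of the following:
\begin{enumerate}
\item[(A)] every $\rho_v$ is de Rham (for example crystalline), with arbitrary Hodge--Tate weights;
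\item[(B)] for every $\tau$, the $\tau$-Sen weights are pairwise distinct.
\end{enumerate}
Then $\{\delta'\mid(\rho,\delta')\in Y(U^p)\}=W(\rho)$. In case \textup{(A)}, for every refinement $\phi$ and every $\bh\in\Omega$,
\[\Hom_{G_p}\big(C(\phi,\bh),\widehat S(U^p,L)[\fm_\rho]^{\rm an}\big)\ne0\iff\bh\ge\bh_\phi.\]
\end{theorem}

For crystalline $\rho$, these conclusions are due to Breuil--Hellmann--Schraen \cite{BHS3} in regular weights and to Wu \cite{Wu1,Wu2} in general. The main theorem of \cite{Wu2} assumes that $U^p$ is small and that the Taylor--Wiles hypothesis holds: $p>2$, $F/F^+$ is unramified, $G$ is quasi-split at all finite places, $U^p$ is hyperspecial at inert places, $\zeta_p\notin F$, and $\overline\rho$ is irreducible with adequate image over $F(\zeta_p)$. Theorem \ref{intro} needs none of these conditions. In particular $\overline\rho$ may be trivial, and $\rho$ may be induced or have finite image.

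The extensions in \cite{BD,He} to potentially crystalline and Steinberg points also use patching, and Qian \cite{Qia} treats the local analogue of the conjecture in regular weights. For modular forms, patching-free results were obtained by Breuil--Emerton \cite{BE}, Bergdall \cite{Ber} and Pan \cite{Pan}. See also Jiang \cite{Jia} on classicality for Hilbert modular forms.

In \cite{BHS3,Wu1,Wu2}, patching allows one to move $\rho_v$ into general position, find companions there, and specialize. The eigenvariety itself is too small for this, and we use two other arguments.

For (a) and for the constituents, we glue the sheaves of eigenforms at the possible companion points into one module $\cV$ over the local model of \cite{BHS3,Wu1}. We prove that $\cV$ has \emph{finite projective dimension}. In codimension one this follows from an approximation by classical forms, which extends to non-simple roots the principle of Ding and Wu that partially classical forms are partially de Rham (see \cite{Wu1}). The rest is commutative algebra. Multiplicities of constituents then become intersection numbers, which are positive by a theorem of Kurano--Roberts.

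For (b) in non-regular weights there are no classical forms on which to use intertwining operators. We add Fontaine's operator to Kostant's cubic Dirac operator. The sum has square zero, and its cohomology is a \emph{smooth} representation of $G_p$ whose Jacquet module detects the refinements that occur.

\begin{remark}
We do not obtain the whole conjecture. Reducible or non-generic $\rho$ and non-integral weights are not covered by Theorem \ref{intro}. If $\rho$ is neither de Rham nor regular, we solve (a) (Theorem \ref{weights}) but not (b).
\end{remark}

Sections \ref{sec:galois} and \ref{sec:hw} contain preliminaries on Galois representations and on highest weight vectors. The two main arguments are in \S\ref{sec:pd} and \S\ref{sec:dirac}. We apply them to the eigenvariety in \S\ref{sec:global}.

\subsection{Notation}
The normalizations are those of \cite{Wu2}; the cyclotomic character has weight one. The field $L/\Q_p$ is finite and large enough, and $\cR$ is the Robba ring. Let $B=TN\subset G_p$ be the upper triangular subgroup, $T_0$ and $N_0$ the groups of integral points, and $T^+=\{z\in T\mid zN_0z^{-1}\subset N_0\}$. The monoid $T^+$ acts on $N_0$-invariants by Hecke operators, normalized as averages. The Lie algebras over $L$ are $\fg=\prod_\tau\mathfrak{gl}_n\supset\fb=\ft\oplus\fn$, and $Z(\fg)$ is the centre of $U(\fg)$. We write $M(\bh)$ for the Verma module of highest weight $\lambda(\bh)$ and $L(\bh)$ for its simple quotient. In these coordinates the dot action permutes the entries of $\bh$. Smooth induction is unnormalized. Finally $S=L[[x_{\tau,i}]]$, with maximal ideal $\fm_S$.

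\section{Fontaine's operator and triangulations}\label{sec:galois}

Let $K/\Q_p$ be finite and let $R$ be an Artinian local $L$-algebra with residue field $L$. Let $r$ be a representation of $\mathrm{Gal}(\overline K/K)$ on $R^n$ whose reduction has integral Sen weights. The $\tau$-component $D_\tau$ of $D_{\rm pdR}(r)$ is free of rank $n$ over $R$. It carries Fontaine's operator $\nu$ and an increasing filtration $\Fil_b=\Fil^{-b}$ by $\nu$-stable direct summands. We recall the following from \cite{Fon} and \cite[\S3]{BHS3}.
\begin{itemize}
\item The representation $r$ is de Rham if and only if $\nu=0$ for all $\tau$.
\item Its $\tau$-Sen polynomial is $\prod_b\det(\mathsf T-b-\nu\mid\Fil_b/\Fil_{b-1})$.
\item The pair $(D_\tau,\nu)$ is an exact functor of $\Drig(r)[1/t]$. On $\cR_R(\delta)[1/t]$, the operator $\nu$ is the nilpotent part of $\mathrm{wt}_\tau(\delta)$.
\end{itemize}
Thus a triangulation of $\Drig(r)[1/t]$ gives a $\nu$-stable flag $\cF_\bullet$ in $D_\tau$. If $R=L$, the $i$-th character of the induced triangulation of $\Drig(r)$ has as $\tau$-weight the least $b$ such that $\Fil_b\cap\cF_i\not\subset\cF_{i-1}$. By passing to the limit we use these constructions over complete local rings.

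For $k\ge1$ and any family $r$ over a rigid space, put
\[\cC_{\tau,k}(r)=H^1\big(\Gamma_K,D^+_{\rm dif}(\End r)_\tau/t^{k+1}\big).\]
Locally this is the cokernel of a map of vector bundles, so it is coherent and commutes with base change. In the situation above, Fontaine's description of the cohomology of almost de Rham representations gives
\begin{equation}\label{coker}
\cC_{\tau,k}(r)=\mathrm{coker}\big(\mathrm{ad}\,\nu\mid\Fil_0\End D_\tau/\Fil_{-k-1}\End D_\tau\big).
\end{equation}
In particular, the Fitting ideal $\Fitt_n\cC_{\tau,k}$ vanishes at every de Rham point having two $\tau$-weights that differ by $k$, since the fibre there has dimension at least $n+1$.

The next lemma adapts the length argument of \cite[\S2.3]{BC}; compare \cite[\S3.4, \S3.7]{BHS3}.

\begin{lemma}\label{descent}
Let $R$ be a complete Noetherian local $L$-algebra with residue field $L$. Let $r$ be a representation on $R^n$ and let $\delta_1,\dots,\delta_n:K^\times\to R^\times$ be characters, all continuous modulo each $\fm_R^j$. Suppose that no $\delta_i/\delta_{i'}$ with $i\ne i'$ is algebraic modulo $\fm_R$. Call a finite-dimensional $R$-algebra $R'$ \emph{trianguline} if $\Drig(r\otimes R')[1/t]$ has a filtration with successive graded pieces $\cR_{R'}(\delta_i)[1/t]$.

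If the kernels of the maps from $R$ to trianguline algebras have intersection zero, then each $R/\fm_R^j$ is trianguline, with a unique filtration.
\end{lemma}
\begin{proof}
Finite products and quotients of trianguline algebras are trianguline. By Chevalley's lemma, it suffices to show that the image $R_0$ of $R$ in a non-zero trianguline algebra $R'$ is trianguline.

Put $\mathbf D=\Drig(r\otimes R_0)(\delta_1^{-1})[1/t]$, and consider the left exact functor $\Psi(M)=H^0(\mathbf D\otimes_{R_0}M)$ on finite $R_0$-modules. Extending scalars to a residue field of $R'$ shows that $\dim\Psi(L)\le1$. Hence $\dim\Psi(M)\le\dim M$ for all $M$. Equality holds for $R'$, hence for all its subquotients, and so $\Psi(R_0)\to\Psi(L)\neq0$ is onto.

A lift of a non-zero element defines a map $\cR_{R_0}[1/t]\to\mathbf D$. As a map of modules it is a split injection, because this holds modulo the nilpotent maximal ideal. By counting dimensions, the lift generates $\Psi(R_0)$ and $\Psi(R')$. It therefore gives the unique possible first step of the filtration, and the quotient satisfies the same hypotheses. We conclude by induction on $n$. The same dimension count gives uniqueness over $R/\fm_R^j$.
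\end{proof}

\section{Highest weight vectors}\label{sec:hw}

\subsection{The antidominant projective}
In this subsection and in \S\ref{sec:pd}, the factors of $\fg$ may have different sizes. We refer to \cite{Hum} for category $\cO$ and translation functors.

Let $\cO_S$ be the deformed category $\cO$. Its objects are the finitely generated, locally $\fn$-nilpotent $U(\fg)\otimes S$-modules that are sums of subspaces on which $\ft$ acts by $\mu+(x_{\tau,i})$, with $\mu$ integral. It contains the deformed Verma modules $\tM(\bh)$ and their duals $\tM(\bh)^\vee$.

Fix a Weyl group orbit $\Omega$ and let $\chi$ be its infinitesimal character. Let $E$ be the irreducible algebraic representation with extremal weights $\Omega$, and put
\[\tP=\mathrm{pr}_\chi(\tM(\mathbf 0)\otimes E),\qquad P=\tP/\fm_S\tP.\]
The module $\tP$ is self-dual and is the projective cover of the antidominant simple module. It has a Verma flag in which each $\tM(\bh)$, $\bh\in\Omega$, occurs once. Over $\Frac S$ it is the direct sum of these Verma modules. For $\Omega'\subset\Omega$, let $\tP_{\Omega'}$ be the image of $\tP$ in the sum of the summands indexed by $\Omega'$.

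\begin{lemma}\label{bigproj}
Fix $\tau$ and $b\in\Z$, and put $I(\bh)=\{i\mid h_{\tau,i}\le b\}$.
\begin{enumerate}
\item For each subset $I$, the module $\tP_{\{I(\bh)=I\}}$ is $S$-flat.
\item The module $\tP_{\{h_{\tau,1}>b\}}$ is $S$-flat. Let $\fl$ be the Levi subalgebra obtained by splitting off the first coordinate of the $\tau$-factor. If $b$ is a $\tau$-weight, the kernel of $\tP_{\{h_{\tau,1}\le b\}}\to\tP_{\{h_{\tau,1}<b\}}$ is parabolically induced from the analogue $\tP_\fl$ of $\tP$ for $\fl$ and the orbit $\{h_{\tau,1}=b\}$.
\item Let $i<j$ and $h^+_{\tau,i}>h^+_{\tau,j}$, and let $\bh^-$ be obtained from $\bh^+$ by exchanging these entries. After localizing $S$ at $\varpi=x_{\tau,i}-x_{\tau,j}$, the module $P'=\tP_{\{\bh^+,\bh^-\}}$ fits in exact sequences
\begin{gather*}
0\to\tM(\bh^+)\to P'\to\tM(\bh^-)\to0,\\ 0\to\tM(\bh^-)^\vee\to P'\to\tM(\bh^+)^\vee\to0,
\end{gather*}
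and the composite $\tM(\bh^-)^\vee\to\tM(\bh^-)$ vanishes modulo $\varpi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take the more singular block in which the $\tau$-weights $\le b$ are replaced by $0$ and all other weights by $1$. Translate its deformed dual Verma module indexed by $I$ to the block of $\Omega$. The result is $S$-flat, and generically it is the sum of the $\tM(\bh)$ with $I(\bh)=I$. By adjunction its top is the antidominant simple module, so it is a quotient of $\tP$.

(2) Filter $E$ by the first coordinate of the $\tau$-weights. By the tensor identity, $\tP$ acquires a filtration whose graded pieces are induced from the modules $\tP_\fl$, the larger values of $h_{\tau,1}$ forming the submodules. This gives the second assertion. The dual filtration gives the first.

(3) Modulo $\varpi$, the infinitesimal characters of $\tM(\bh^\pm)$ differ from those of the other Verma factors. So $P'$ is a self-dual direct summand of the localization of $\tP$, which gives the two sequences. Modulo $\varpi$, the module $\tM(\bh^-)$ is simple and $\tM(\bh^+)$ is not. If the composite were non-zero modulo $\varpi$, it would be an isomorphism, and so would $\tM(\bh^+)\to\tM(\bh^+)^\vee$. This is impossible.
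\end{proof}

\subsection{An exact functor}\label{sec:functor}
Let $V$ be a locally $\Q_p$-analytic representation of $G_p$ that is isomorphic to $C^{\rm an}(G_0,L)^{\oplus s}$ over some compact open subgroup $G_0$. Then $V$ is an injective $U(\fg)$-module. Indeed, the Banach algebras defining the distribution algebra of $G_0$ are flat over $U(\fg)$ (\cite[Thm.~3.13]{SS}, \cite[Rem.~3.2]{ST}). By duality, $\Hom_\fg(-,V)$ is exact on finitely generated modules, as in \cite[Lem.~5.2.5]{BHS3}, and Baer's criterion applies.

The following construction is that of \cite[\S5.2]{BHS3} and \cite[\S3]{HHS}. Fix a branch of the logarithm. If $M\in\cO_S$ has finite length, the action of $\fb$ on $M$ integrates to $B$, with $z\in T$ acting in weight $\mu$ by $z^\mu\exp(\sum x_{\tau,i}\tau(\log z_i))$. Then $\Hom_\fg(M,V)$ is a smooth representation of $B$. Fix a strictly contracting element $z_0\in T^+$.

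\begin{lemma}\label{fitting}
Let $\psi$ be a smooth character of $T$. The $\psi|_{T_0}$-isotypic part of $\Hom_\fg(M,V)^{N_0}$ is the direct sum of a finite-dimensional space on which $z_0-\psi(z_0)$ is nilpotent and a space on which it is bijective.
\end{lemma}
\begin{proof}
If $M$ is a Verma module, this space is an increasing union of Banach spaces with compact inclusions, and $z_0$ maps each of them continuously into the preceding one \cite[\S4.2]{Eme}. So Riesz theory applies. The space is an exact functor of $M$, and the property passes to kernels, cokernels and extensions. Hence it holds for all $M$ of finite length.
\end{proof}

Let $\cH$ be a commutative algebra acting on $V$ by continuous $G_p$-endomorphisms,and let $\fm\subset\cH$ be a finitely generated maximal ideal with residue field $L$. Define $\cM_\psi(M)$ as the dual of the generalized eigenspace for $\fm$ and $\psi$ in $\Hom_\fg(M,V)^{N_0}$. It is finite-dimensional and exact in $M$. For any $M\in\cO_S$, put $\cM_\psi(M)=\varprojlim_j\cM_\psi(M/\fm_S^jM)$. By Artin--Rees, this is an exact $S$-linear functor from $\cO_S$ to finite $S$-modules. Such a functor preserves regular sequences, so it sends $S$-flat objects to free modules.

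\subsection{Approximation by locally algebraic vectors}
Fix $\tau$ and $k\ge1$. Let $\Lambda$ be the set of integral $\bh'$ such that $L(\bh')$ is finite-dimensional and $h'_{\tau,a}-h'_{\tau,a+1}=k$ for some $a$. Let $V_{\tau,k}\subset V$ be the closure of the sum of the images of all $\fg$-maps $L(\bh')\to V$ with $\bh'\in\Lambda$.

\begin{proposition}\label{density}
Let $i<j$, $h_{\tau,i}-h_{\tau,j}=k$ and $\varpi=x_{\tau,i}-x_{\tau,j}$. Let $\widetilde L$ be the image of the canonical map $\tM(\bh)\to\tM(\bh)^\vee/\varpi$. Then every $\fg$-map from a finite length quotient of $\widetilde L$ to $V$ takes values in $V_{\tau,k}$.
\end{proposition}
\begin{proof}
Let $v\in V$ be the image of the highest weight vector. Let $U_m$ be the $p$-adic completion of $U(p^m\prod_\tau\mathfrak{gl}_n(\cO_L))$, with $p$ inverted. Choose $m$ so large that $u\mapsto uv$ extends continuously to $U_m$. Let $J\subset U_m$ be the common annihilator of the $L(\bh')$, $\bh'\in\Lambda$. It is a closed two-sided ideal, topologically spanned by its weight spaces $J_\gamma$.

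The Harish-Chandra projection $\mathrm{HC}(u)$ of $u\in J_0$ is an analytic function on the polydisc $\mathbb B=\{|\bh'|\le|p|^{-m}\}$. Let $\mathcal Z\subset\mathbb B$ be the common zero set of these functions.

\emph{Step 1: $\mathcal Z$ contains the hyperplane $h'_{\tau,i}-h'_{\tau,j}=k$.} Since $\Lambda\subset\mathcal Z$, this holds for $j=i+1$ by Zariski density. To go further we use an analytic version of a classical argument on primitive ideals.

Let $\beta$ be a simple root, with standard root vectors $e,f$. Let $\bh'\in\mathcal Z$, and suppose that $\kappa=\langle\bh',\beta^\vee\rangle\notin\Z_{>0}$. We claim that $s_\beta\bh'\in\mathcal Z$. Modulo the closed left ideal generated by the other positive root vectors, any $u\in J_0$ equals $\sum_{a\ge0}(p^mf)^ag_a(p^me)^a$, where $g_a\to0$ in $\cO(\mathbb B)$ and $g_0=\mathrm{HC}(u)$. On $f^l$ times the highest weight vector of $M(\bh')$, the element $u$ acts by
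\[\Theta(l)=\sum_{a\ge0}p^{2ma}g_a\big(\bh'-(l-a)\beta\big)\prod_{a'=0}^{a-1}(l-a')(\kappa-l+a').\]
This function is analytic on the disc $|l|\le|p|^{-m}$. For integers $l\ge0$ we have
\[0=\mathrm{HC}(e^luf^l)(\bh')=\Theta(l)\,l!\,(\kappa-1)\cdots(\kappa-l).\]
Hence $\Theta=0$. As $\Theta(\kappa)=g_0(s_\beta\bh')$, the claim follows.

Now take $\beta$ to be the root $(j-1,j)$. The condition on $\kappa$ holds on a Zariski dense subset of the hyperplane for $(i,j-1)$, and $s_\beta$ maps this hyperplane to the one for $(i,j)$. Induction on $j$ finishes Step 1.

\emph{Step 2: $Jv=0$.} Let $u\in J_\gamma$. Modulo the closure of $U_m\fn$, it is a finite sum of elements of $U(\overline\fn)$ multiplied by functions on $\mathbb B$. Expanding these functions at $\bh$ gives a vector of $\tM(\bh)$ whose image in $V$ is $uv$. Its Shapovalov pairings are the expansions of the $\mathrm{HC}(u'u)$ with $u'\in U(\fg)_{-\gamma}$. By Step 1 they are divisible by $\varpi$. So this vector vanishes in $\widetilde L$, and $uv=0$.

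\emph{Step 3.} Working componentwise, we may regard $v$ as a function on $G_0$. By Hahn--Banach, we must show that $\mu(v)=0$ for every distribution $\mu$ that kills all functions which are locally matrix coefficients of the $L(\bh')$, $\bh'\in\Lambda$. Let $G_1\subset G_0$ be a sufficiently small uniform open subgroup. For $g\in G_0$, the series
\[u_g=\sum_{a\ge0}\frac1{a!}\int_{gG_1}\big(\log(g^{-1}g')\big)^a\,d\mu(g')\]
converges in $U_m$, because the moments of $\mu$ on $gG_1$ are bounded. Taylor's formula gives $\mu(1_{gG_1}v')=(u_gv')(g)$, both for $v'=v$ and for algebraic functions $v'$. The second case shows that $u_g\in J$. The first then gives $\mu(v)=\sum_{g\in G_0/G_1}(u_gv)(g)=0$.
\end{proof}

\section{Projective dimension over the local model}\label{sec:pd}

\subsection{The local model}\label{sec:model}
Let $D_\tau$ be the standard representation of the $\tau$-factor of $\fg$, with its standard flag $\cF_\bullet$. Let $\mathrm{Fl}$ be the variety of increasing filtrations of the $D_\tau$ with jumps given by $\Omega$. Its Schubert cell $C_\bh$ is defined by the condition that $\Fil_b\cap\cF_i\not\subset\cF_{i-1}$ in $D_\tau$ if and only if $h_{\tau,i}\le b$. Up to a smooth fibration, the local model of \cite{BHS3,Wu1} is
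\[X=\{(\nu,\Fil)\in\fb\times\mathrm{Fl}\mid\nu\text{ preserves }\Fil\}.\]
We denote the diagonal entries of $\nu$ by $x_{\tau,i}$, and their zero locus by $\overline X\subset X$.

Over $C_\bh$, the schemes $X$ and $\overline X$ are vector bundles, of total dimensions $\dim\fb$ and $\dim\fn$. Let $X_\bh$ and $Z_\bh$ be the closures of these bundles. Since $X$ is locally cut out by $\dim\mathrm{Fl}$ equations, it is a local complete intersection. Where $\nu$ is regular semisimple, $X$ is smooth and is the disjoint union of the $X_\bh$. On this part of $X_\bh$, the space $\Fil_bD_\tau$ is the sum of the eigenlines for the $x_{\tau,i}$ with $h_{\tau,i}\le b$.

Fix $y\in\overline X(L)$ and put $R=\widehat\cO_{X,y}$, an $S$-algebra. Let $\fq$ be a prime of $R$ lying over a height one prime of $S$. It contains at most one element $\varpi=x_{\tau,i}-x_{\tau,j}$ with $i<j$. After a unipotent upper triangular change of basis over $R_\fq$, the operator $\nu$ becomes diagonal, except possibly for a block
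\[\begin{pmatrix}x_{\tau,i}&u\\0&x_{\tau,j}\end{pmatrix}\quad\text{on }D'=\langle e_i,e_j\rangle.\]
The projectors of this decomposition are polynomials in $\nu$, so they preserve $\Fil$.

We call $\fq$ \emph{critical} if it contains such a $\varpi$ and the filtration of $D'$ has a step of rank one spanned by $e_i+ce_j$ with $c\in\fq$. If $\fq$ is not critical, it lies on only one $X_\bh$, and it lies over $C_\bh$. If $\fq$ is critical, the stability of the line under $\nu$ reads
\[c(\varpi+cu)=0.\]
Locally $X$ then has two components. One is $X_{\bh^-}$, on which $c=0$ and $h^-_{\tau,i}<h^-_{\tau,j}$. The other is $X_{\bh^+}$, on which $\varpi+cu=0$, where $\bh^+$ is obtained from $\bh^-$ by exchanging the two entries.

\begin{definition}\label{balanced}
Let $\cM$ be an exact $S$-linear functor from $\cO_S$ to finite $S$-modules. An $R$-module structure on $\cV=\cM(\tP)$, extending its $S$-module structure, is \emph{balanced} if:
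\begin{enumerate}
\item for each $\bh\in\Omega$, the summand $\cM(\tM(\bh))\otimes\Frac S$ of $\cV\otimes\Frac S$ is the part supported on $X_\bh$;
\item for each critical $\fq$, we have $\ker(\varpi+cu)=c\cV_\fq$ and $\ker c=(\varpi+cu)\cV_\fq$ in $\cV_\fq$.
\end{enumerate}
\end{definition}

\subsection{Finiteness of the projective dimension}
Step 3 below is a depth argument in the spirit of Huneke--Wiegand \cite{HW}.

\begin{theorem}\label{pd}
A balanced module $\cV$ has finite projective dimension over $R$.
\end{theorem}
\begin{proof}
We use induction on $\dim\fn$. If $\fn=0$, then $R$ is regular. Otherwise choose a factor of size at least two and drop its index $\tau$ from the notation. We write $\cV_{\Omega'}=\cM(\tP_{\Omega'})$. This is the image of $\cV$ in the corresponding summand of $\cV\otimes\Frac S$.

Let $b$ be the least integer such that $\cF_1\subset\Fil_b$ at $y$. The components $X_\bh$ with $h_1<b$ do not contain $y$. By Lemma \ref{bigproj}(2),
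\[\cV_0:=\cV_{\{h_1\le b\}}=\cV_{\{h_1=b\}}=\cM(\Ind\tP_\fl),\]
and this module is $S$-free. Choose a basis of $D/\Fil_b$ over $R$, of cardinality $d$ say. Let $\ba\in\fm_R^{\oplus d}$ be the image of $e_1$, and let $\Phi$ be the matrix of $\nu-x_1$. Then $\Phi\ba=0$. Put $\Delta=\det\Phi$.

We will twice use the following fact: an inclusion of a free $S$-module in a finite torsion-free $S$-module is an equality if it is so in codimension one.

\emph{Step 1: $\cV/\ba\cV=\cV_0$.} The entries of $\ba$ kill $\cV_0$, since they do so generically. Let $p_I\in R$ be the Pl\"ucker coordinates of $\Fil_b$. Those with $1\notin I$ lie in the ideal $(\ba)$. Order the subsets $I$ lexicographically, so that those containing $1$ come first. Define $\cV_I$, $\cV_{\le I}$ and $\cV_{<I}$ by the corresponding conditions on $I(\bh)=\{i\mid h_i\le b\}$. It suffices to prove that
\begin{equation}\label{plucker}
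p_I\cV_{\le I}=\ker(\cV_{\le I}\to\cV_{<I}).
\end{equation}
On $X_\bh$, the function $p_I$ vanishes if $I(\bh)<I$, and it is invertible over $\Frac S$ if $I(\bh)=I$. So the left side of \eqref{plucker} is contained in the right side and is isomorphic to $\cV_I$. It is therefore free, by Lemma \ref{bigproj}(1).

We may thus check \eqref{plucker} at a prime $\fq$ over a height one prime of $S$ with $\cV_{I,\fq}\ne0$. By \S\ref{sec:model}, either $p_I$ is a unit at $\fq$ and there is nothing to prove, or $\fq$ is critical, $I=I(\bh^+)>I(\bh^-)$, and $p_I$ is $c$ times a unit. In the second case \eqref{plucker} reads $c\cV_\fq=\ker(\varpi+cu)$, which holds by assumption.

\emph{Step 2: multiplication by $\Delta$ induces an $S$-split injection $\cV_0\to\cV$.} On $X_\bh$ we have $\Delta=\prod_{h_j>b}(x_j-x_1)$. So $\Delta$ induces an injection
\[\cV_0\hookrightarrow\ker(\cV\to\cV_{\{h_1>b\}}),\]
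whose target is a direct summand of $\cV$ by Lemma \ref{bigproj}(2). We check surjectivity at a prime $\fq$ as above with $\cV_{0,\fq}\ne0$. Either $\Delta$ is a unit at $\fq$, or $\fq$ is critical with $i=1$ and $h_1^-=b$. In the second case $\Delta$ is $\varpi+cu$ times a unit, and surjectivity reads $(\varpi+cu)\cV_\fq=\ker c$.

\emph{Step 3: Koszul homology.} The rows of $\Phi$ are cycles $\zeta_1,\dots,\zeta_d$ of degree one in the Koszul complex of $\ba$, and their product is $\Delta$ in top degree. We claim that
\begin{equation}\label{koszul}
\textstyle\bigwedge(\zeta_1,\dots,\zeta_d)\otimes\cV_0\longrightarrow H_*(\ba;\cV)
\end{equation}
is an isomorphism. Multiplying a relation by a complementary monomial and using Step 2 shows that it is injective. The same argument applies after any base change on $S$.

Suppose that $\fq$ is a minimal prime of the support of the cokernel, and put $\fp=\fq\cap S$. Let $d'$ be the corank of $\Phi$ modulo $\fq$. Since $\fq\supset(\ba)$, the line $\cF_1$ lies in $\Fil_b$ modulo $\fq$. Hence
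\begin{equation}\label{height}
d'\le\#\{j\ne1\mid x_j-x_1\in\fp\}\le\mathrm{ht}\,\fp.
\end{equation}
Row and column operations over $R_\fq$ bring $\Phi$ to the form $\mathrm{diag}(1,\Phi')$, with $\Phi'$ of size $d'$, and bring $\ba$ to $(0,\ba')$. Then \eqref{koszul} is a sum of shifts of the analogous map for $(\Phi',\ba')$.

Complete at $\fq$, so that the modules become finite free over $\widehat S_\fp$. A section of $\cV\to\cV_0$ lifts the map for $(\Phi',\ba')$ to a map of complexes. Its cone is a perfect complex over the regular ring $\widehat S_\fp$, with non-zero homology of finite length. The minimal model of the cone therefore has length at least $\mathrm{ht}\,\fp$. On the other hand, modulo $\fp$ our map is injective on homology, and it is bijective in degree zero by Step 1. So the minimal model lies in degrees $1,\dots,d'$ and has length less than $d'$. This contradicts \eqref{height}, and the claim follows.

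\emph{Step 4.} Let $X'\subset X$ be the locus $\cF_1\subset\Fil_b$, and put $R'=R/(\ba)=\widehat\cO_{X',y}$. Near $y$ in $\fb\times\mathrm{Fl}$, split the filtration and write $\nu$ in blocks. Then $X$ is defined by the entries of the blocks below the diagonal, and $\Phi$ and $\ba$ extend off $X$. The identity $(\nu-x_1)e_1=0$ shows that $-\Phi\ba$ is the image of the $\Fil_b$-component of $e_1$ under the block $\Fil_b\to D/\Fil_b$. That component is unimodular. Hence the entries of $\Phi\ba$ are part of a regular sequence $(\eta,\Phi\ba)$ defining $X$. The sequence $(\eta,\ba)$ defines $X'\subset X$, so it is also regular.

By Tate's theorem \cite[Thm.~4]{Tat}, a free resolution of $R'$ over $R$ is obtained from the Koszul complex of $\ba$ by adjoining divided power variables that kill the $\zeta_i$. Tensor it with $\cV$ and filter by the degree in these variables. Since \eqref{koszul} is an isomorphism, we obtain
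\[\cV\otimes_R^{\mathbf L}R'=\cV_0.\]
It thus suffices to show that $\cV_0$ has finite projective dimension over $R'$.

Passing to $\cF_1\oplus D/\cF_1$ defines, near $y$, a map from $X'$ to the local model $X_\fl$ of $\fl$. It is smooth, being a composite of two affine bundles: one first lifts $\Fil_{b-1}$ from $D/\cF_1$ to $D$, and then lifts $\nu$ so as to preserve it.

The module $\cV_0$ is balanced over $X_\fl$ for the functor $\cM\circ\Ind$. Condition (1) is clear. A prime of $R'$ over a critical prime for $X_\fl$ is critical for $X$, with the same ideals $(c)$ and $(\varpi+cu)$. There $x_1$ is a simple eigenvalue, so $\ba=0$ and $\cV_0=\cV$ locally. This gives condition (2). By induction, $\cV_0$ has finite projective dimension over the completion of $X_\fl$. By smoothness, the same holds over $R'$.
\end{proof}

\subsection{Multiplicities}
Let $\mathbf x^!$ denote intersection with all the divisors $x_{\tau,i}=0$. Define a homomorphism $\mathfrak C$, from the Grothendieck group of the block of $\Omega$ to the group of top-dimensional cycles on $\overline X$, by $\mathfrak C(M(\bh))=\mathbf x^![X_\bh]$.

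\begin{lemma}\label{cycles}
The cycle $\mathfrak C(L(\bh))$ is effective and contains $Z_\bh$.
\end{lemma}
\begin{proof}
For regular $\Omega$, this is the description of characteristic cycles in \cite[\S2.4, Thm.~2.4.7]{BHS3}.

In general, let $\pi$ be the proper map from the local model with complete flags to $X$. It maps the component indexed by a Weyl group element $w$ birationally onto $X_\bh$, where $\bh$ is $w$ applied to the increasing ordering. As $\pi_*$ commutes with $\mathbf x^!$, it corresponds under $\mathfrak C$ to translation onto the block of $\Omega$.

Choose the shortest $w$ that gives $\bh$. The simple module indexed by $w$ translates to $L(\bh)$, so $\mathfrak C(L(\bh))$ is effective and contains $\pi_*[Z_w]$. The Schubert cell of $w$ maps isomorphically onto $C_\bh$, so $\pi_*[Z_w]=[Z_\bh]$.
\end{proof}

\begin{corollary}\label{positive}
Suppose that $\cV=\cM(\tP)$ is balanced and non-zero. Then $\cM(L(\bh))\ne0$ if and only if $y$ lies in the support of $\mathfrak C(L(\bh))$. In particular, $\cM(L(\bh))\ne0$ if $y\in Z_\bh$.
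\end{corollary}
\begin{proof}
The module $\cV$ has depth $\dim\ft$. By Theorem \ref{pd} and the Auslander--Buchsbaum formula, it has a free resolution $F_\bullet$ over $R$ of length $e=\dim\fn$. The restriction of $F_\bullet$ to $\overline X$ has homology of finite length. For an $e$-dimensional cycle $Z$ on $\overline X$, put
\[m(Z)=\mathrm{ch}_e(F_\bullet)\cap[\widehat Z_y]\in\Q,\]
where $\mathrm{ch}_e$ is the localized Chern character \cite{Rob}.

Kurano and Roberts \cite{KR} proved the following. Over an $e$-dimensional quotient of a regular local ring containing $\Q$, a complex of finite free modules in degrees $0,\dots,e$ with non-zero homology of finite length has positive $\mathrm{ch}_e$ on the fundamental cycle. Hence, for $Z$ effective, $m(Z)>0$ if $y$ lies in the support of $Z$, and $m(Z)=0$ otherwise.

The ring $R$ is regular at the generic points of the support of $\cV$. So $\mathrm{ch}_e(F_\bullet)\cap[\widehat X_{\bh,y}]$ is the cycle of the module $\cV_{\{\bh\}}$. Localized Chern characters commute with intersection with divisors, whence
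\[m(\mathfrak C(M(\bh)))=\deg\mathbf x^![\cV_{\{\bh\}}]=\mathrm{rank}_S\cV_{\{\bh\}}=\dim_L\cM(M(\bh)).\]
By additivity, $\dim_L\cM(L(\bh))=m(\mathfrak C(L(\bh)))$. Now apply Lemma \ref{cycles}.
\end{proof}

\section{A smooth representation from the Dirac operator}\label{sec:dirac}

We keep the notation $V,\cH,\fm$ of \S\ref{sec:functor}, and assume that $A=\varprojlim\cH/\fm^j$ is flat over $\cH$. Let $\fm_\chi\subset Z(\fg)$ be the kernel of $\chi$, and put
\[\widehat V=V[\fm_\chi^\infty]\otimes_\cH A.\]
By Artin--Rees, $V[\fm_\chi^\infty]$ is an injective $U(\fg)$-module. By Lazard's theorem, $\widehat V$ is a filtered colimit of finite sums of copies of it, so $\widehat V$ is injective too.

Let $\mathsf C$ be the element of the $\fm_\chi$-adic completion of $Z(\fg)$ that acts by $\sum x_{\tau,i}^2$ on each $\tM(\bh)$, $\bh\in\Omega$. For $\xi\in\fg$, put $q(\xi)=\sum_\tau\mathrm{tr}(\xi_\tau^2)$. Let $\mathrm{Cl}^\pm$ be the Clifford algebras of $\fg$ with relations $\xi^2=\pm q(\xi)$. Suppose that we are given $\nu\in\fg\otimes A$ such that
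\begin{equation}\label{casimir}
q(\nu)=\mathsf C\quad\text{on }\widehat V.
\end{equation}
Since $\mathsf C$ kills $P$, left multiplication by $\nu$ makes
\[\cK_\psi=\cM_\psi(P)^*\otimes_L\mathrm{Cl}^-\]
a finite-dimensional $\Z/2$-graded complex.

\begin{proposition}\label{dirac}
There is a smooth representation $H$ of $G_p$ with the following property. For every smooth character $\psi$ of $T$, the complex $\cK_\psi$ is acyclic if and only if $\Ext^*_{G_p}(H,\Ind_B^{G_p}\psi)=0$ in the category of smooth representations.
\end{proposition}
\begin{proof}
\emph{Step 1: a complex of representations.} Let $\alpha:\fg\to\mathrm{Cl}^+$ be the spin lift of the adjoint action. Let $\mathbb S$ be the space $\mathrm{Cl}^+$, on which $\xi\in\fg$ acts by left multiplication by $\alpha(\xi)-\frac{n-1}2\sum_\tau\mathrm{tr}\,\xi_\tau$. This is an algebraic representation, and its weights are all $\le-\lambda(\mathbf 0)$. Its weight space $\mathbb S_0$ of weight $-\lambda(\mathbf 0)$ is non-zero.

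We use the cubic Dirac operator of \cite{AM,Kos}, transported by the automorphism $\xi\mapsto\xi-\frac{n-1}2\sum_\tau\mathrm{tr}\,\xi_\tau$ of $U(\fg)$. It is an odd invariant element $\mathcal D\in U(\fg)\otimes\mathrm{Cl}^+$ with two properties.
\begin{enumerate}
\item[(i)] $\mathcal D^2$ is the element of $Z(\fg)$ that acts on $M(\bh)$ by $\sum h_{\tau,i}^2$.
\item[(ii)] For $\xi\in\fg\subset\mathrm{Cl}^+$ and any $\fg$-module $M$, the operator $\frac12(\mathcal D\xi+\xi\mathcal D)$ on $M\otimes\mathbb S$ is the diagonal action of $\xi$.
\end{enumerate}

Let $V'$ be the translation of $\widehat V$ to the block of $M(\mathbf 0)$. It is a $G_p$-stable direct summand of $\widehat V\otimes E^*$. Soergel's description of the action of the centre under translation \cite[Prop.~1.4(ii)]{BG} says that the element in (i) acts on $V'$ as $\mathsf C\otimes1$. Put
\[\cK=V'\otimes\mathbb S\otimes\mathrm{Cl}^-,\qquad\partial=\mathcal D+\nu.\]
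Here the tensor product is $\Z/2$-graded and $G_p$ acts trivially on $\mathrm{Cl}^-$. The operator $\partial$ commutes with $G_p$, and $\partial^2=\mathsf C-q(\nu)=0$. The terms of $\cK$ are injective $U(\fg)$-modules. Let $H$ be the total cohomology of $\cK$.

\emph{Step 2: $H$ is smooth.} By (ii), $\fg$ maps cycles to boundaries. Lazard's theorem presents $\cK$ as a filtered colimit of locally analytic representations, with $\partial$ induced by continuous equivariant maps between them. A cycle therefore comes from a vector $v$ in the kernel of one of these maps, and this kernel is a closed subrepresentation. For small $\xi$ we have $\exp(\xi)v-v=\xi v'$, where $v'=\sum_a\xi^av/(a+1)!$ lies in the same kernel. So an open subgroup fixes the class of $v$.

\emph{Step 3: the $\fb$-invariants.} Every highest weight vector of $V'$ has weight $\lambda(\mathbf 0)$. Hence every $\fn$-nilpotent weight vector of $V'$ has weight $\le\lambda(\mathbf 0)$. Comparing with the weights of $\mathbb S$ and using adjunction, we get
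\[\cK^\fb=\Hom_\fg(M(\mathbf 0),V')\otimes\mathbb S_0\otimes\mathrm{Cl}^-=\Hom_\fg(P,\widehat V)\otimes\mathbb S_0\otimes\mathrm{Cl}^-,\]
where $B$ acts through its smooth action on the first factor.

Clifford multiplication by $\fn$ kills $\mathbb S_0$. So $\mathcal D$ acts on $\cK^\fb$ through an odd element of the Clifford algebra of $\ft$. By (ii) this element anticommutes with $\ft$, so it is zero. Thus $\partial=\nu$ on $\cK^\fb$.

\emph{Step 4: the Jacquet module.} Let the subscript $(\psi)$ denote localization at the maximal ideal of $L[T^+]\otimes U(\ft)$ defined by $\psi$.

By injectivity, $\cK^\fn$ is quasi-isomorphic to the total complex of $\bigwedge^\bullet\fn^*\otimes\cK$. The latter has a finite filtration whose graded pieces have cohomology $\bigwedge^a\fn^*\otimes H$. For $a>0$, all weights of $\ft$ on these spaces are non-zero. Since $N_0$ acts smoothly on $\cK^\fn$, it follows that the total cohomology of $(\cK^{N_0})_{(\psi)}$ is
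\[H':=(H^{N_0})_{(\psi)}=(H_N)_{(\psi)}.\]

Put $u=z_0-\psi(z_0)$, and let $\cK'$ be the cone of $u$ on $(\cK^{N_0})_{(\psi)}$. The module $\cK^{N_0}$ is injective over $U(\ft)$. So the Koszul complex of $\ft$ on $\cK'$ is quasi-isomorphic to the cone of $u$ on $((\cK^\fb)^{N_0})_{(\psi)}$. By Step 3 and Lemma \ref{fitting}, this is quasi-isomorphic to the cone of the nilpotent operator $u$ on $\cK_\psi\otimes\mathbb S_0$.

If an endomorphism of a complex is nilpotent on cohomology, then its cone has zero (resp.\ finite-dimensional) cohomology exactly when the complex does. Apply this to $u$ on $\cK_\psi$, and successively to a basis of $\ft$ on $\cK'$. We find that the kernel and cokernel of $u$ on $H'$ are finite-dimensional, and that both vanish if and only if $\cK_\psi$ is acyclic.

By Nakayama's lemma, both vanish if and only if $\mathrm{Tor}_*^{L[T/T_0]}(H'\otimes\psi^{-1},L)=0$. The dual of this space is $\Ext^*_T(H_N,\psi)$, which equals $\Ext^*_{G_p}(H,\Ind_B^{G_p}\psi)$ by Frobenius reciprocity.
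\end{proof}

\section{Companion points on the eigenvariety}\label{sec:global}

\subsection{The eigenvariety}
Let $\widehat S(U^p,L)$ be the space of continuous $L$-valued functions on $G(F^+)\backslash G(\mathbb A_{F^+}^\infty)/U^p$, and put $V=\widehat S(U^p,L)^{\rm an}$. A torsion-free compact open subgroup $G_0\subset G_p$ acts freely on this quotient, with finitely many orbits. So $V$ is as in \S\ref{sec:functor}.

Let $\mathbb T$ be the completed Hecke algebra generated by the spherical operators at almost all split places, and let $\fX$ be its rigid generic fibre. The action of $\mathbb T$ is given by a continuous map $\mathbb T\to M_s(\cO_L[[G_0]])$. It therefore extends to an action of $\cH=\cO(\fX)$ on $V$ (cf.\ \cite[\S3.1]{BHS1}). The eigenvariety $Y=Y(U^p)\subset\fX\times\widehat T$ is the support of the coherent sheaf dual to $J_B(V)$.

We use the following standard facts. None of them involves patching.
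\begin{enumerate}
\item[(F1)] The algebra $\mathbb T$ acts semisimply on the locally algebraic vectors of $V$. An eigenvector of type $L(\bh)$ has an associated Galois representation, which is de Rham above $p$ with Hodge--Tate weights $\bh$ (\cite[Thm.~7.2.1]{EGH}; for $F^+=\Q$ use the base change of \cite{Shi}). These representations interpolate to a determinant over the Noetherian ring $\mathbb T$ \cite{Che}.
\item[(F2)] The space $Y$ is reduced. It has a Zariski dense set of points, accumulating at each of its elements, of the form $(\rho,\delta_{\phi,\bh})$ with every $\rho_v$ crystalline and strictly trianguline of parameter $z^\bh\phi$ (\cite[Ch.~7]{BC}, \cite[\S7]{Bre}).
\end{enumerate}

Since $\overline\rho$ is arbitrary, $\fX$ need not carry a family of Galois representations, and we use the following substitute. The Cayley--Hamilton algebra $\mathcal A$ of the determinant is finite over $\mathbb T$ \cite[Prop.~3.6]{WE}. It is an Azumaya algebra over the Zariski open absolutely irreducible locus $\fX^{\rm irr}$ \cite{Che}. The left $\mathcal A$-module quotients of $\mathcal A$ that are locally free of rank $n$ are parametrized by a projective morphism $\pi:\mathfrak P\to\fX$, defined algebraically over $\mathbb T[1/p]$. The space $\mathfrak P$ carries a family of Galois representations, and over $\fX^{\rm irr}$ it is a Severi--Brauer fibration.

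By accumulation, the points of (F2) remain Zariski dense in the preimage $Y^{\rm irr}$ of $\fX^{\rm irr}$. So their preimages are Zariski dense in the reduced space $\mathfrak P\times_\fX Y^{\rm irr}$. On this space the Sen weights are therefore given by the weight of the universal parameter. Moreover, by \cite[Cor.~6.3.10]{KPX}, after a proper birational modification each $\Drig(\rho_v)[1/t]$ has a filtration whose graded pieces are locally given by the universal parameter.

From now on we fix $\rho\in\fX^{\rm irr}(L)$ with integral Sen weights, and we let $\Omega$ be the set of their orderings. By the above, every point of $Y$ over $\rho$ has the form $(\rho,\delta_{\phi,\bh})$, with $\phi$ a refinement and $\bh\in\Omega$. We then say that $\phi$ \emph{occurs}.

Take $\fm=\fm_\rho$. The ring $A=\widehat\cO_{\fX,\rho}$ is flat over $\cH$ by \cite[Rem.~3.2]{ST}, and it carries a deformation $\rho_A$ of $\rho$. After a choice of bases, Fontaine's operators for $\rho_A$ form an element $\nu\in\fg\otimes A$. Part (1) of the next lemma is the density argument of \cite{DPS}.

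\begin{lemma}\label{global}
\begin{enumerate}
\item The identity \eqref{casimir} holds.
\item The ideal $\Fitt_n\cC_{\tau,k}(\rho_A)$ kills $V_{\tau,k}[\fm^\infty]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) An element $z\in Z(\fg)$ is a symmetric polynomial in $\bh$. Evaluating it at the Sen weights gives $\zeta(z)\in\cO(\mathfrak P)$. Choose $g\in\mathbb T$ that is non-zero at $\rho$, vanishes outside $\fX^{\rm irr}$, and kills the cokernel of $\cO_\fX\to\pi_*\cO_{\mathfrak P}$. Then $g\zeta(z)$ comes from some $a\in\cH$.

By (F1), $g(gz-a)$ kills the locally algebraic vectors, which are dense in $V$. As $g$ is a unit in $A$, we get $z=\zeta(z)$ on $\widehat V$. Passing to completions, the formula for the Sen polynomial in \S\ref{sec:galois} shows that $\mathsf C$ acts by $\sum_{\tau,b}\mathrm{tr}(\nu_\tau^2\mid\Fil_b/\Fil_{b-1})=q(\nu)$.

(2) Let $\mathfrak Z\subset\fX$ be the reduced Zariski closure of the eigensystems of the locally algebraic vectors that define $V_{\tau,k}$. Its ideal $\mathfrak a\subset\cH$ kills $V_{\tau,k}$ by (F1), and it generates the ideal sheaf of $\mathfrak Z$ because $\fX$ is quasi-Stein.

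The image under $\pi$ of the zero locus of $\Fitt_n\cC_{\tau,k}$ is Zariski closed. Its union with $\fX\setminus\fX^{\rm irr}$ contains these eigensystems, by (F1) and \eqref{coker}, so it contains $\mathfrak Z$. On an affinoid neighbourhood of $\rho$ in $\fX^{\rm irr}$ over which $\pi$ has a section, the Fitting ideal thus vanishes on the reduced space $\mathfrak Z$. Hence $\Fitt_n\cC_{\tau,k}(\rho_A)\subset\mathfrak aA$.
\end{proof}

\subsection{The companion points}
Suppose that $\rho$ is multiplicity free, and let $\phi$ be a refinement. Put $\cM_\phi=\cM_{\psi_\phi}$. By the universal property of $J_B$, the module $\cM_\phi(\tM(\bh))$ is the completed stalk at $(\rho,\delta_{\phi,\bh})$ of the sheaf defining $Y$. Hence
\[(\rho,\delta_{\phi,\bh})\in Y\iff\cM_\phi(M(\bh))\ne0,\]
and $\phi$ occurs if and only if $\cV_\phi:=\cM_\phi(\tP)$ is non-zero. Assume that $\phi$ occurs.

Identify the completions of $\widehat T$ at the characters $\delta_{\phi,\bh}$ with the completion at $\psi_\phi$, by twisting. Let $\cE$ be the image of $A\widehat\otimes\widehat\cO_{\widehat T,\psi_\phi}$ in $\End_S(\cV_\phi)$. The module $\cV_\phi$ is $S$-free, and generically it is the sum of the free modules $\cM_\phi(\tM(\bh))$. So $\cE$ embeds in the product of the completed local rings of $Y$ at the points $(\rho,\delta_{\phi,\bh})$.

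By the theorem on formal functions, each of these rings embeds in the product of the completed local rings at the points above it on the modification of \cite{KPX}. Algebraic twists disappear after inverting $t$, so Lemma \ref{descent} applies to $\cE$. We obtain flags $\cF_\bullet$ in the modules $D_\tau\otimes_A\cE$, with $\nu$ acting on the graded pieces by the $x_{\tau,i}$. Bases adapted to these flags define a point $y_\phi\in\overline X(L)$ over the cell $C_{\bh_\phi}$, and a map of $S$-algebras $R=\widehat\cO_{X,y_\phi}\to\cE$.

\begin{proposition}\label{isbalanced}
The $R$-module $\cV_\phi$ is balanced.
\end{proposition}
\begin{proof}
We drop the index $\phi$. On $\cM(\tM(\bh))$, the $\tau$-Sen polynomial is $\prod_i(\mathsf T-h_{\tau,i}-x_{\tau,i})$. So $\nu$ has characteristic polynomial $\prod_{h_{\tau,i}\le b}(\mathsf T-x_{\tau,i})$ on $\Fil_bD_\tau$. This gives condition (1) of Definition \ref{balanced}.

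Let $\fq$ be critical, and put $k=h^+_{\tau,i}-h^+_{\tau,j}>0$. We compute the cokernel in \eqref{coker} over $R_\fq$. The operator $\mathrm{ad}\,\nu$ is invertible on the maps between different blocks of $D_\tau$. Each of the $n-2$ eigenlines contributes a copy of $R_\fq$. In the basis $(e_i+ce_j,e_j)$ of $D'$, the operator $\nu$ has matrix
\[\begin{pmatrix}x_{\tau,i}+cu&u\\0&x_{\tau,j}-cu\end{pmatrix},\]
while $\Fil_0\End D'$ consists of the upper triangular matrices and $\Fil_{-k-1}\End D'=0$. So the cokernel is $R_\fq^n\oplus R_\fq/(u,\varpi)$, and its $n$-th Fitting ideal is $(u,\varpi)$.

Apply $\cM(-)_\fq$ to the sequences of Lemma \ref{bigproj}(3). We get exact sequences
\[0\to\ker(\varpi+cu)\to\cV_\fq\to\cV^-\to0,\qquad0\to\ker c\to\cV_\fq\to\cV^+\to0,\]
where $\cV^\pm=\cV_{\{\bh^\pm\},\fq}$. The first kernel injects into $\cV^+$, and the second injects into $\cV^-$.

The image of $\ker(\varpi+cu)$ in $\cV^+/\varpi\cV^+$ is a quotient of $\cM(\widetilde L)_\fq$, with $\widetilde L$ as in Proposition \ref{density} for $\bh^+$. By that proposition and Lemma \ref{global}(2), this image is killed by $u$. Inside $\cV^+$ we therefore have
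\[u\cdot\ker(\varpi+cu)\subset\varpi\cV^+=uc\,\cV^+.\]
On $\cV^+$ the element $u$ divides $\varpi$, so it acts injectively. We conclude that $\ker(\varpi+cu)=c\cV_\fq$.

By the last assertion of Lemma \ref{bigproj}(3), the image of $\ker c$ in $\cV^-$ lies in $\varpi\cV^-$. The latter is the image of $(\varpi+cu)\cV_\fq$. Hence $\ker c=(\varpi+cu)\cV_\fq$.
\end{proof}

\begin{theorem}\label{weights}
Let $\rho$ be absolutely irreducible and multiplicity free, with integral Sen weights. Let $\phi$ be a refinement that occurs, and let $\bh\in\Omega$.
\begin{enumerate}
\item $\cM_\phi(L(\bh))\ne0$ if and only if $y_\phi$ lies in the support of $\mathfrak C(L(\bh))$. This holds whenever $y_\phi\in Z_\bh$.
\item $(\rho,\delta_{\phi,\bh})\in Y(U^p)$ if and only if $\bh\ge\bh_\phi$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) follows from Proposition \ref{isbalanced} and Corollary \ref{positive}.

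If $\cM_\phi(M(\bh))\ne0$, then $y_\phi\in X_\bh$. So $C_{\bh_\phi}$ lies in the closure of $C_\bh$, which means that $\bh\ge\bh_\phi$. Conversely, $y_\phi\in Z_{\bh_\phi}$, so $\cM_\phi(L(\bh_\phi))\ne0$. If $\bh\ge\bh_\phi$, then $L(\bh_\phi)$ is a constituent of $M(\bh)$, and exactness gives $\cM_\phi(M(\bh))\ne0$.
\end{proof}

\begin{theorem}\label{main}
Under the hypotheses of Theorem \ref{intro}, every refinement of $\rho$ occurs. Consequently $\{\delta'\mid(\rho,\delta')\in Y(U^p)\}=W(\rho)$.
\end{theorem}
\begin{proof}
The second assertion follows from the first and Theorem \ref{weights}(2).

Any two composition series of an object of finite length are linked by a chain of modifications of a single step. So it suffices to consider a refinement $\phi$ that occurs and a refinement $\phi'$ obtained from it by exchanging $\phi_{v,i}$ and $\phi_{v,i+1}$. The corresponding rank two subquotient of $\Drig(\rho_v)[1/t]$ is then split. By genericity, $\phi_{v,i}/\phi_{v,i+1}\ne|\cdot|_v^{\pm1}$.

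Let $Q\supset B$ be the parabolic subgroup of $G_p$ with a single block $\GL_2(F_v^+)$, in positions $i,i+1$. The intertwining operator for $\GL_2$ gives
\begin{equation}\label{intertwine}
\Ind_B^Q\psi_\phi\simeq\Ind_B^Q\psi_{\phi'},\quad\text{hence}\quad\Ind_B^{G_p}\psi_\phi\simeq\Ind_B^{G_p}\psi_{\phi'}.
\end{equation}

\emph{Case \textup{(A)}.} The space $\cM_\phi(P)^*$ is a non-zero module over $\cE/\fm_S\cE$. Over this ring, $\nu$ is conjugate to an element of $\fn\otimes\cE/\fm_S\cE$, and conjugation does not change $\cK_{\psi_\phi}$ up to isomorphism. The entries of this element lie in the maximal ideal, because $\rho$ is de Rham.

The subspace $\fn$ is isotropic, so $\mathrm{Cl}^-$ is free over $\bigwedge\fn$. Thus $\cK_{\psi_\phi}$ is a sum of Koszul complexes of commuting nilpotent operators on a non-zero finite-dimensional space, and it is not acyclic. By Lemma \ref{global}(1), Proposition \ref{dirac} and \eqref{intertwine}, the complex $\cK_{\psi_{\phi'}}$ is not acyclic either. Hence $\cM_{\phi'}(P)\ne0$, and $\phi'$ occurs.

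\emph{Case \textup{(B)}.} Here $\mathrm{Fl}$ is the variety of complete flags, and $Z_\bh$ is the closure of the conormal bundle of $C_\bh$. Since the rank two subquotient is split, the value of $\nu$ at $y_\phi$ lies in the nilradical of $\mathrm{Lie}(Q)\otimes L$. So $y_\phi$ is conormal to an orbit of the corresponding parabolic group on $\mathrm{Fl}$. Let $C_\bh$ be the open cell of this orbit. Then $y_\phi\in Z_\bh$, and $h_{\tau,i}>h_{\tau,i+1}$ for all embeddings $\tau$ of $F_v^+$.

By these inequalities, the action of $\mathrm{Lie}(Q)$ on $L(\bh)$ integrates to $Q$. So $\sigma=\Hom_\fg(L(\bh),V[\fm])$ is a smooth representation of $Q$. By Lemma \ref{fitting} and Frobenius reciprocity, for every $\psi$ we have
\[\cM_\psi(L(\bh))\ne0\iff\Hom_T(\sigma_N,\psi)\ne0\iff\Hom_Q(\sigma,\Ind_B^Q\psi)\ne0.\]
These conditions hold for $\psi_\phi$ by Theorem \ref{weights}(1). By \eqref{intertwine} they hold for $\psi_{\phi'}$, so $\phi'$ occurs.
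\end{proof}

\subsection{The locally analytic socle}

\begin{corollary}\label{socle}
Let $(\rho,\delta)\in Y(U^p)$, where $\rho$ is absolutely irreducible, generic and de Rham above $p$. For every refinement $\phi$ and every $\bh\in\Omega$, there is a non-zero map
\[C(\phi,\bh)\longrightarrow\widehat S(U^p,L)[\fm_\rho]^{\rm an}\]
of $G_p$-representations if and only if $\bh\ge\bh_\phi$. If every $\rho_v$ is crystalline, any such map is injective.
\end{corollary}
\begin{proof}
Breuil's adjunction formula (\cite[\S4]{Bre}, \cite[\S5.2]{BHS3}) identifies the space of these maps with
\[\Hom_{T^+}\big(\psi_\phi,\Hom_\fg(L(\bh),V[\fm])^{N_0}\big).\]
This is non-zero exactly when $\cM_\phi(L(\bh))\ne0$. By Theorem \ref{main}, the refinement $\phi$ occurs.

If $\cM_\phi(L(\bh))\ne0$, then $\cM_\phi(M(\bh))\ne0$, so $\bh\ge\bh_\phi$ by Theorem \ref{weights}(2). Conversely, let $\bh\ge\bh_\phi$. As $\rho$ is de Rham,
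\[y_\phi\in\{0\}\times C_{\bh_\phi}\subset\{0\}\times\overline{C_\bh}\subset Z_\bh,\]
and Theorem \ref{weights}(1) applies. In the generic crystalline case $C(\phi,\bh)$ is topologically irreducible (see \cite[\S5.3]{Wu2}), which gives the last assertion.
\end{proof}

\end{document}
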